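# The discrete spherical maximal theorem on Heisenberg groups and other two-step nilpotent groups

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

Let $B:\mathbb Z^d\times\mathbb Z^d\to\mathbb Z^m$ be bilinear and antisymmetric, and let $G=\mathbb Z^d\times\mathbb Z^m$ with
$$(x,u)(y,v)=(x+y,\;u+v+B(x,y)).$$
Passing to the subgroup generated by the elements $(y,0)$, we assume that the values of $B$ generate $\mathbb Z^m$. The discrete Heisenberg group $\mathbb H_n$ is the case $d=2n$, $\mathbb Z^d=\mathbb Z[i]^n$, $m=1$, $B(x,y)=\operatorname{Im}\sum \bar x_jy_j$.

Let $G$ act on the right on a $\sigma$-finite measure space $X$, preserving measure; for example, $X=G$. Write $U(g)f(\xi)=f(\xi g)$ and $U(y)=U(y,0)$. Let $r_d(\lambda)$ count the $y\in\mathbb Z^d$ with $|y|^2=\lambda$. When $r_d(\lambda)>0$, put
$$A_\lambda f=\frac1{r_d(\lambda)}\sum_{|y|^2=\lambda}U(y)f,\qquad A_*f=\sup_\lambda|A_\lambda f|.$$
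The problem is whether the Magyar–Stein–Wainger theorem on $A_*$ survives when $G$ is not commutative.

**Best previous results.**

* For $G=\mathbb Z^d$ and finite $p$, Magyar, Stein and Wainger (Ann. of Math. 155, 2002) proved that $A_*$ is bounded on $\ell^p$ exactly when $d\ge5$ and $p>d/(d-2)$. Ionescu (2004) proved the restricted weak type endpoint, and Magyar (2002) the pointwise ergodic theorem.
* For continuous spheres in two-step Lie groups, work of Nevo–Thangavelu, Müller–Seeger and Narayanan–Thangavelu led to the sharp theorem of Ryu and Seeger, the source paper. That paper does not consider discrete groups.
* On discrete two-step groups, maximal theorems are known for solid horizontal balls (Ionescu–Magyar–Stein–Wainger, Acta Math. 198, 2007) and polynomial sequences (Ionescu–Magyar–Mirek–Szarek, Invent. Math. 231, 2023). They do not cover spheres.

I know of no earlier bound for $A_*$, for any finite $p$, on a nonabelian $G$. This account is from memory, as I could not search the literature.

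**Theorem A.** *Let $G=\mathbb H_n$ and $1\le p<\infty$. Then $A_*$ is bounded on $\ell^p(G)$ if and only if $n\ge3$ and $p>n/(n-1)$. In this range it is bounded on $L^p(X)$ for every action.*

**Theorem B.** *Let $G$ be arbitrary, $d\ge9$ and $p>d/(d-4)$. Then $\|A_*f\|_p\le C(d,p)\|f\|_p$, with a constant independent of $m$, $B$ and the action.*

**Theorem C.** *In the range of Theorem A or B, suppose that $X$ is a probability space on which every finite-index subgroup acts ergodically. Then $A_\lambda f\to\int f$ almost everywhere as $\lambda\to\infty$, for every $f\in L^p(X)$.*

Theorem A settles the problem for Heisenberg groups. I do not claim that Theorem B is sharp.

**The idea taken from Ryu and Seeger.** After a Fourier transform in the centre, their mixed Hessian has the form "definite plus skew". They obtain bounds uniform in the skew part by a pairing that annihilates it. They recover the loss at degenerate frequencies through orthogonality involving the radius.

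Here the matrix is $2\alpha I-S$ modulo $1$. Definiteness is unavailable, and modulo a prime such a matrix can lose half its rank. Lemma 2 is an arithmetic way to annihilate the skew part, and it gives Theorem B. On $\mathbb H_n$ we recover the whole loss by orthogonality involving $\alpha$, the variable dual to the squared radius (§6.1).

I also use the circle-method setup of Magyar–Stein–Wainger and the interpolation scheme of Bourgain and Ionescu. Moments of Ramanujan sums are used as in work of Bourgain and Kesler–Lacey–Mena. The splitting of scales in §4 follows Bourgain and the two nilpotent papers above.

## 2. Preliminaries

Write $e(t)=e^{2\pi it}$. The letters $N,H,P,L$ denote powers of two, with $N\ge4$. Unmarked norms are $L^2$ norms or $L^2$ operator norms. Constants never depend on the action. *The ergodic case* means that $X$ is as in Theorem C, $f\in L^2$ and $\int f=0$.

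We quote three facts.

**(F1)** For $d\ge5$, $r_d(\lambda)\asymp\lambda^{d/2-1}$. For $d\le4$, $1\le r_d(4^k)\le24$. A nonzero $w\in\mathbb Z[i]$ has $O_\epsilon(|w|^\epsilon)$ divisors.

**(F2)** (Calderón, Tempelman.) The boxes $\mathcal B_r=\{|x|_\infty\le r,\ |u|_\infty\le r^2\}$, $r\geq 1$, form a doubling Følner family. Hence $\mathcal Mf=\sup_r|\mathcal B_r|^{-1}\sum_{g\in\mathcal B_r}U(g)|f|$ is bounded on $L^p$ for $p>1$. For ergodic probability actions, the box averages of $f$ converge a.e. to $\int f$.

**(F3)** (Ionescu–Magyar–Stein–Wainger, with Calderón transference.) The operator $f\mapsto\sup_{r\ge1}r^{-d}\sum_{|y|\le r}U(y)|f|$ is bounded on $L^p$ for $p>1$. This is not needed for $\mathbb H_n$.

**Necessity in Theorem A.** If $f$ is the indicator of the identity, then $A_*f(x,0)\ge 1/r_d(|x|^2)$. Thus $\|A_*f\|_p^p\ge\sum_{r_d(\lambda)>0} r_d(\lambda)^{1-p}$. By (F1), this diverges unless $d\ge5$ and $p>d/(d-2)$.

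**Central multipliers.** By the spectral theorem, $U(0,v)=\int_{\mathbb T^m}e(v\cdot\theta)\,dE(\theta)$. Write $b(\Theta)=\int b\,dE$. These operators commute with every $U(g)$, and
$$U(x)U(y)=e(\Theta\cdot B(x,y))\,U(x+y).$$
For finite sums,
$$\Big\|\sum_hU(h)c_h(\Theta)\Big\|\le\sup_\theta\sum_h|c_h(\theta)|.\tag{1}$$
Indeed, $|\langle U(h)c_h(\Theta)f,g\rangle|\le\||c_h|^{1/2}(\Theta)f\|\,\||c_h|^{1/2}(\Theta)g\|$, and we apply Cauchy–Schwarz in $h$.

**Differencing.** Let $\Lambda\subset\mathbb R^k$ be a lattice and $Q$ a symmetric convex body. Every translate of $CQ$ contains $O_{C,k}(\#(\Lambda\cap Q))$ points of $\Lambda$. To see this, cover it by translates of $Q/2$ and take differences.

## 3. Scalar plus skew, modulo one

Fix a smooth $\chi$ with $1_{|y|\le1}\le\chi\le1_{|y|\le2}$, and put
$$T_{N,\alpha}=N^{-d}\sum_y\chi(y/N)e(\alpha|y|^2)U(y).$$
Define the skew matrix $S_\theta$ by $y\cdot S_\theta h=\theta\cdot B(y,h)$. For a real $d\times d$ matrix $M$, let
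$$\sigma_N(M)=N^{-d}\#\{(h,l)\in\mathbb Z^{2d}:|h|_\infty\le N,\ |Mh-l|_\infty\le1/N\}.$$

**Lemma 1.** $\|T_{N,\alpha}b(\Theta)\|\lesssim\sup_\theta|b(\theta)|\,\sigma_N(2\alpha I-S_\theta)^{1/2}$.

*Proof.* We have $T_{N,\alpha}^*T_{N,\alpha}=\sum_{|h|\le4N}U(h)c_h(\Theta)$, where, with $M=2\alpha I-S_\theta$,
$$c_h(\theta)=e(\alpha|h|^2)N^{-2d}\sum_y\chi(y/N)\chi((y+h)/N)\,e(y\cdot Mh).$$
Poisson summation gives $|c_h(\theta)|\lesssim N^{-d}\sum_l(1+N|Mh-l|)^{-d-1}$. By differencing, $\sum_h|c_h(\theta)|\lesssim\sigma_N(M)$. Apply (1) to $|b|^2c_h$. ∎

**Lemma 2.** $\sigma_N(M)^2\lesssim\sigma_N(M+M^\top)$.

*Proof.* Poisson summation in $y$ and differencing give
$$N^{-2d}\sum_{y,h}e^{-\pi(|y|^2+|h|^2)/N^2}e(y\cdot Mh)=N^{-d}\sum_{h,l}e^{-\pi|h|^2/N^2-\pi N^2|Mh-l|^2}\asymp\sigma_N(M).$$
The left side is unchanged when $M$ is transposed. So $\sigma_N(M^\top)\asymp\sigma_N(M)$.

Let $\Lambda,\Lambda'$ be the sets of $h$ counted for $M$ and $M^\top$. Their sumset has $O(N^d)$ elements. Hence some element has $\gtrsim N^d\sigma_N(M)^2$ representations $h+h'$. Subtracting one representation from all of them gives that many vectors $w\in(\Lambda-\Lambda)\cap(\Lambda'-\Lambda')$. Each has $|w|_\infty\le2N$, and $(M+M^\top)w$ is within $4/N$ of $\mathbb Z^d$ in each coordinate. Differencing finishes the proof. ∎

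Let $(\mathbb F,\mathcal O,\kappa)$ be $(\mathbb R,\mathbb Z,1)$ or $(\mathbb C,\mathbb Z[i],2)$. For $\gamma\in\mathbb F/\mathcal O$, define
$$\operatorname{ht}_N(\gamma)=\min_{0\ne q\in\mathcal O}\max\big(|q|,\ N^2\operatorname{dist}(q\gamma,\mathcal O)\big).$$
The pigeonhole principle gives $1\le\operatorname{ht}_N\le2N$.

**Lemma 3.** There are $O((N/\operatorname{ht}_N\gamma)^\kappa)$ pairs $(h,l)\in\mathcal O^2$ with $|h|\le2N$ and $|h\gamma-l|\le2/N$.

*Proof.* By differencing, it suffices to count pairs with $|h|\le N/2$ and $|h\gamma-l|\le1/(2N)$. Two such pairs satisfy $|hl'-h'l|\le1/2$, so they are proportional. If a nonzero pair exists, all pairs are therefore multiples $t(q,a)$, $t\in\mathcal O$, of one coprime pair with $q\neq0$. The inequalities force $|t|\operatorname{ht}_N\gamma\le N$. ∎

We record three consequences. For $M=2\alpha I-S_\theta$ we have $M+M^\top=4\alpha I$. Also $\sigma_N(4\alpha I)\lesssim\sigma_N(\alpha I)$, by the map $h\mapsto4h$ and differencing. So on every $G$,
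$$\|T_{N,\alpha}\|\lesssim\operatorname{ht}_N(\alpha)^{-d/4}.\tag{2}$$
On $\mathbb H_n$, the matrix $M$ is multiplication by $2\alpha+i\theta$ on $\mathbb C^n$. Hence
$$\|T_{N,\alpha}b(\Theta)\|\lesssim\sup_\theta|b(\theta)|\operatorname{ht}_N(2\alpha+i\theta)^{-n}.\tag{3}$$
Finally, fix all coordinates of $h$ except $h_j$ and use only row $i$ of $M$. Differencing and Lemma 3 give
$$\sigma_N(M)\lesssim\operatorname{ht}_N(M_{ij})^{-1}.\tag{4}$$

## 4. From one scale to all scales

**Lemma 4.** Let $K\ge10$ be an integer. Assume that:

* $\psi:\mathbb Z^d\to\mathbb C$ is $q\mathbb Z^d$-periodic, with $q\le K$ and $|\psi|\le1$;
* $\phi\in C^1(\mathbb R^d)$ is supported in $|y|\le2$, with $|\phi|\le1$ and $|\nabla\phi|\le K$;
* $\mathcal R\subset\mathbb T^m$ consists of points of order at most $K$;
* each $\eta_\rho$, $\rho\in\mathcal R$, is $K$-Lipschitz on $\mathbb R^m$, bounded by $1$, and supported in $|t|\le K$.

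For $N\ge K^{10}$, put
$$k_N(y)=\psi(y)N^{-d}\phi(y/N),\qquad b_N(\theta)=\sum_{\rho\in\mathcal R}\eta_\rho(N^2(\theta-\rho)),$$
and $V_N=b_N(\Theta)\sum_yk_N(y)U(y)$. If $\|V_N\|\le D$ for all these $N$, where $D\ge1/K$, then
$$\big\|\sup_N|V_Nf|\big\|\lesssim D(\log K)^2\|f\|.$$
In the ergodic case, $V_Nf\to0$ a.e.

*Proof.* Schur's test for the operator matrix $(E_iE_j^*)$ gives
$$\sum_i\|E_if\|^2\le\Big(\sup_i\sum_j\|E_iE_j^*\|\Big)\|f\|^2.\tag{5}$$
The spectral subspaces $\mathcal H_\rho$ of the balls $|\theta-\rho|\le K^{-3}$ are mutually orthogonal and $G$-invariant. All $V_N$ vanish on the orthogonal complement of their sum. We may therefore prove operator-norm and square-sum estimates on one $\mathcal H_\rho$ at a time. There we put $\Delta=|\Theta-\rho|$.

*Step 1: smoothness and cancellation.* Let $R\le N$ be a common multiple of $q$ and the order of $\rho$. Then
$$\|V_N(U(x)-I)\|\lesssim K|x|/N\quad(x\in R\mathbb Z^d),\qquad\|V_N\Delta\|\lesssim KN^{-2}.\tag{6}$$
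The second bound follows from the support of $b_N$. For the first, note that $\|k_N(\cdot-x)-k_N\|_{\ell^1}\lesssim K|x|/N$. Also $\rho\cdot B(y,x)\in\mathbb Z$, so $|e(\theta\cdot B(y,x))-1|\lesssim K|x|/N$ on the supports.

Define
$$\operatorname{osc}_N(g)=\max_{x\in R\mathbb Z^d,\ |x|_\infty\le3N}\|(U(x)-I)g\|+KN^2\|\Delta g\|.$$
Taking adjoints in (6) gives
$$\operatorname{osc}_N(V_{N'}^*g)\lesssim K^2(N/N')\|g\|\qquad(N\le N').\tag{7}$$

Let $\Gamma=\eta_\rho(0)(\int\phi)R^{-d}\sum_{z\in[0,R)^d}\psi(z)U(z)$, which is independent of $N$. We claim that
$$\|(V_N-\Gamma)g\|\lesssim\operatorname{osc}_N(g)+KRN^{-1}\|g\|.\tag{8}$$
Write $y\in\operatorname{supp}k_N$ as $z+x$, with $z\in[0,R)^d$ and $x\in R\mathbb Z^d$. Then $U(y)=U(z)U(x)e(-\Theta\cdot B(z,x))$, and
$$|e(-\theta\cdot B(z,x))b_N(\theta)-\eta_\rho(0)|\lesssim KN^2|\theta-\rho|.$$
Thus $\|U(y)b_N(\Theta)g-\eta_\rho(0)U(z)g\|\lesssim\operatorname{osc}_N(g)$. Now (8) follows by summing against $k_N$ and using the Riemann sum estimate
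$$\sum_{y\equiv z\ (R)}k_N(y)=\psi(z)R^{-d}\Big(\int\phi+O(KR/N)\Big).\tag{9}$$

*Step 2: the scales $N\le N_*:=2^{K^2}$.* There are at most $K^2$ such scales. On $\mathcal H_\rho$ take $R=q\operatorname{ord}(\rho)\le K^2$. For any increasing sequence $N_i$ of these scales, put $E_i=V_{N_{i+1}}-V_{N_i}$. By (7) and (8),
$$\|E_iE_j^*\|\lesssim\min(D^2,K^22^{-|i-j|})+K^{-7}.$$
So (5) gives $\sum_i\|E_if\|^2\lesssim D^2\log K\,\|f\|^2$, first on each $\mathcal H_\rho$ and then on $L^2$. The Rademacher–Menshov inequality
$$\max_{0\le j\le J}|a_j|\le|a_0|+\sum_{2^l\le J}\Big(\sum_{(i+1)2^l\le J}|a_{(i+1)2^l}-a_{i2^l}|^2\Big)^{1/2}$$
now gives the required bound on these scales.

*Step 3: the scales $N\ge N_*$.* Take $R=K!$ for every $\rho$, so that $R^2\le N_*$. Modify $k_N$ on $[0,R)^d$, by $O(KR/N)$ in $\ell^1$, so that (9) has no error term. The resulting operators $\tilde V_N$ satisfy
$$\sum_{N\ge N_*}\|\tilde V_N-V_N\|\lesssim KR/N_*\lesssim D.$$
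They satisfy (8) without its last term. They also satisfy (6), because nonzero $x\in R\mathbb Z^d$ have $|x|\ge R$.

Let $P_N$ be the average of $U(Rx,R^2u)$ over $(x,u)\in\mathcal B_{N/R}$. The map $(x,u)\mapsto(Rx,R^2u)$ is an isomorphism of $G$ onto a finite-index subgroup. Hence (F2) applies to $P_N$, uniformly in $R$.

The operator $P_N$ is a horizontal average times a central multiplier $p_N(\Theta)$. Summing a geometric series gives
$$|\theta-\rho|\,|p_N(\theta)|\lesssim N^{-2}\qquad\text{for }|\theta-\rho|\le KN_*^{-2}.\tag{10}$$
Comparing a box with its translate gives $\|P_N(U(x)-I)\|\lesssim|x|/N$ for $x\in R\mathbb Z^d$. Also $\|(P_N-I)g\|\lesssim\operatorname{osc}_N(g)$ on $\mathcal H_\rho$.

It follows that $\tilde V_{N_*}P_N$, in place of $V_N$, satisfies (6), and satisfies (8) without its last term. Therefore $E_N=\tilde V_N-\tilde V_{N_*}P_N$ obeys
$$\|E_NE_{N'}^*\|\lesssim\min(D^2,K^2N/N')\qquad(N\le N').$$
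By (5), $\sum_N\|E_Nf\|^2\lesssim D^2\log K\,\|f\|^2$.

Next, $[U(y),U(x)]=2i\sin(2\pi\Theta\cdot B(y,x))U(x+y)$. For $|y|\lesssim N_*$ and $x\in R\mathbb Z^d$ with $|x|\lesssim N$, the sine is $O(N_*N|\theta-\rho|)$. So (10) gives
$$\|[\tilde V_{N_*},P_N]\|\lesssim\min(D,N_*/N).$$
Combining these estimates,
$$\sum_{N\ge N_*}\|V_Nf-P_N\tilde V_{N_*}f\|^2\lesssim D^2\log K\,\|f\|^2.$$
Both conclusions now follow from (F2) applied to $\tilde V_{N_*}f$. This function has norm $O(D\|f\|)$, and it has mean zero in the ergodic case. ∎

## 5. The decomposition

We treat two cases together.

**Case A.** Here $G=\mathbb H_n$ with $n\ge3$. Put $\mathcal O=\mathbb Z[i]$, $\gamma(\alpha,\theta)=2\alpha+i\theta$ and $s=n$.

**Case B.** Here $d\ge9$ and $B(x,y)=(x_iy_j-x_jy_i)_{i<j}$. Put $\mathcal O=\mathbb Z$, $\gamma(\alpha,\theta)=\alpha$ and $s=d/4$.

Case B covers every group with the same $d$. Indeed, for any other form $B'$, the map $(x,u)\mapsto(x,\sum_{i<j} u_{ij}B'(e_i,e_j))$ is a surjective homomorphism. Pulling an action back along it preserves $A_\lambda$ and the hypothesis of Theorem C.

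Fix a smooth radial $\zeta$ on $\mathbb F$ with $1_{|t|\le1}\le\zeta\le1_{|t|\le2}$. For a rational point $c\in\mathbb F/\mathcal O$, let $q_c\in\mathcal O$ be its reduced denominator, defined up to a unit. For $1\le H\le N/4$, put
$$\Phi_{N,H}(\gamma)=\sum_{|q_c|\le H}\zeta\big(N^2|q_c|(\gamma-c)/H\big).$$
The summands have disjoint supports, since $|c-c'|\ge|q_cq_{c'}|^{-1}$ for $c\neq c'$. Set $\Phi_{N,1/2}=0$, and $\Phi_{N,H}=1$ for $H>N/4$. Note that $\Phi_{N,H}=1$ wherever $\operatorname{ht}_N\le H$.

Let $\Psi_{N,H}=\Phi_{N,H}-\Phi_{N,H/2}$. These functions sum to $1$ over $H\geq1$, vanish unless $N\ge2H$, and satisfy
$$|\Psi_{N,H}|\le1_{\{\operatorname{ht}_N>H/2\}}.\tag{11}$$
For $N\ge4H$,
$$\Psi_{N,H}(\gamma)=\sum_{|q_c|\le H}\omega_c(N^2(\gamma-c)),\tag{12}$$
where $\omega_c(t)=\zeta(|q_c|t/H)-1_{|q_c|\le H/2}\,\zeta(2|q_c|t/H)$ is independent of $N$.

We may ignore $\lambda\le4$. For $\lambda>4$, choose $N$ with $N^2/4<\lambda\le N^2$. Then $A_\lambda=\sum_HA_\lambda^H$, where
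$$A_\lambda^H=\frac{N^d}{r_d(\lambda)}\int_{\mathbb T}e(-\alpha\lambda)\,T_{N,\alpha}\,\Psi_{N,H}(\gamma(\alpha,\Theta))\,d\alpha.\tag{13}$$
The prefactor is $\asymp N^2$. Since the cutoffs are smooth, these operators have kernels in $\ell^1(G)$.

**Proposition 5.** Put $A_*^Hf=\sup_\lambda|A_\lambda^Hf|$. For $\epsilon>0$ and $1<r<2$,
$$\|A_*^Hf\|_2\lesssim H^{2-s+\epsilon}\|f\|_2,\qquad\|A_*^Hf\|_r\lesssim H^{2+\epsilon}\|f\|_r.$$
In the ergodic case, $A_\lambda^Hf\to0$ a.e. for each $H$.

*Deduction of the theorems.* In both cases $s>2$. Let $s/(s-1)<p\le2$. Interpolating with $r$ close to $1$ gives
$$\|A_*^Hf\|_p\lesssim H^{2-2s/p'+\epsilon}\|f\|_p.$$
For small $\epsilon$ this is summable in $H$, because $p'<s$. Larger $p$ follow by interpolation with the trivial $L^\infty$ bound for $A_*$. This proves Theorems A and B.

In the ergodic case, $\limsup_\lambda|A_\lambda f|\le\sum_{H>H_0}A_*^Hf$ for every $H_0$. The right side tends to $0$ in $L^2$. Since $A_\lambda1=1$, Theorem C holds on $L^2$. Density and the maximal inequality extend it to $L^p$. ∎

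## 6. Proof of Proposition 5 in Case A

Write a nonzero $q\in\mathbb Z[i]$ as $j\varpi$, where $j\in\mathbb N$ and $\varpi$ has coprime real and imaginary parts. Since $1/q=\bar\varpi/(j|\varpi|^2)$, the least positive integer divisible by $q$ is
$$\ell(q)=j|\varpi|^2=|q|^2/j.$$

### 6.1. The $L^2$ bound and convergence

For $N=2H$, the bound is immediate from (3), (11) and (13). Assume $N\ge4H$. Split the points $c$ in (12) into $O(\log^2 2H)$ classes
$$\mathcal C=\{c:\ P/2<|q_c|\le P,\ \ L/2<\ell(q_c)\le L\},\qquad P\le H,\quad L\le P^2.$$
For $c\in\mathcal C$, both $\operatorname{Re}c$ and $\operatorname{Im}c$ have denominator at most $L$. The next lemma says that each central frequency meets few of these points.

**Lemma 6.** At most $\nu=C_\epsilon P^\epsilon(P^2/L)^2$ points of $\mathcal C$ have a given imaginary part modulo $1$.

*Proof.* Let that imaginary part have denominator $k\le L$. Write $c=b/q$ in lowest terms, with $q=j\varpi$ as above. Then $j\le2P^2/L$, and $j|\varpi|^2$ divides $k\operatorname{Im}(b\bar\varpi)$.

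Thus $\varpi\mid k(b\bar\varpi-\bar b\varpi)$. Since $b$ is coprime to $\varpi$, we get $\varpi\mid k\bar\varpi$. So $\varpi$ divides $2k\operatorname{Re}\varpi$ and $2k\operatorname{Im}\varpi$, and hence divides $2k$. This leaves $O(P^\epsilon)$ choices of $\varpi$.

For fixed $q$, the homomorphism $b\mapsto\operatorname{Im}(b/q)$ maps $\mathbb Z[i]/(q)$ onto $\ell(q)^{-1}\mathbb Z/\mathbb Z$. Its fibres have $|q|^2/\ell(q)=j$ elements. Sum over $j\le 2P^2/L$. ∎

Fix a class, and let $\Psi_N^{\mathcal C}$ be its part of (12). By (13), it suffices to bound $\sup_NF_N$, where
$$F_N=N^2\int_{\mathbb T}|T_{N,\alpha}\Psi_N^{\mathcal C}(2\alpha+i\Theta)f|\,d\alpha.$$
By (3) and (11), each operator in this integral has norm $O(H^{-n})$.

*One scale.* Let $\Omega=\{(\alpha,\theta):\Psi_N^{\mathcal C}(2\alpha+i\theta)\ne0\}$. The discs supporting $\Psi_N^{\mathcal C}$ have radius at most $\delta=4H/(PN^2)$.

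There are at most $L^2$ fractions modulo $1$ with denominator at most $L$, and they are $L^{-2}$-separated. Hence the projection of $\Omega$ to the $\alpha$-axis has measure $\lesssim\min(1,L^2\delta)$. By Lemma 6, each section with $\theta$ fixed has measure $\lesssim(1+L^2\delta)\nu\delta$. The product of these two bounds is $\lesssim L^2\delta^2\nu$.

Cauchy–Schwarz in $\alpha$ and the spectral theorem now give
$$\|F_N\|\lesssim N^2H^{-n}\int\|1_\Omega(\alpha,\Theta)f\|\,d\alpha\lesssim N^2H^{-n}L\delta\nu^{1/2}\|f\|\lesssim H^{2-n+\epsilon}\|f\|.$$
Let $K=C_1H^n$, with $C_1$ a large integer. The last estimate handles the $O(\log K)$ scales $N<K^{10}$.

*The scales $N\ge K^{10}$.* There are at most $2L^2$ points $a\in\mathbb T$ with $2a\in\operatorname{Re}\mathcal C$. For each, put
$$\mathcal R_a=\{\rho:2a+i\rho\in\mathcal C\},\qquad f_a=1_{\{\operatorname{dist}(\cdot,\mathcal R_a)\le K^{-3}\}}(\Theta)f.$$
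Lemma 6 gives $\sum_a\|f_a\|^2\le2\nu\|f\|^2$.

Only $\alpha=a+\beta/N^2$ with $|\beta|\le2H/P$ contribute to $F_N$. For such $\alpha$, only points $c$ with real part $2a$ contribute. For fixed $(a,\beta)$, the operator in $F_N$ is therefore the operator $V_N=V_N^{a,\beta}$ of Lemma 4, with $\mathcal R=\mathcal R_a$, $D=CH^{-n}$ and
$$\psi(y)=e(a|y|^2),\qquad\phi(y)=\chi(y)e(\beta|y|^2),\qquad\eta_\rho(t)=\omega_{2a+i\rho}(2\beta+it).$$
Since $V_N^{a,\beta}f=V_N^{a,\beta}f_a$, that lemma gives
$$\Big\|\sup_{N\ge K^{10}}F_N\Big\|\lesssim\frac HP\,H^{-n}(\log K)^2\sum_a\|f_a\|.$$
Here $\sum_a\|f_a\|\le2L\nu^{1/2}\|f\|\lesssim P^{2+\epsilon}\|f\|$. Using $P\le H$ and summing over the classes proves the $L^2$ bound.

In the ergodic case, $V_N^{a,\beta}f\to0$ a.e. for each $(a,\beta)$. At almost every point of $X$, the function $\sup_N|V_N^{a,\beta}f|$ is integrable in $\beta$. Fubini and dominated convergence give $F_N\to0$ a.e.

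### 6.2. The $L^r$ bound

Replacing a supremum by a sum gives
$$\Big\|\sup_{N^2/4<\lambda\le N^2}|A_\lambda f|\Big\|_r\le N^2\|f\|_r.\tag{14}$$
This handles the term $\Phi_{2H,H}=1$. It remains to prove the bound $H^{2+\epsilon}$ for (13) with $\Phi_{N,H}$ in place of $\Psi_{N,H}$, over the scales $N\ge4H$.

Expand $\Phi_{N,H}(\gamma)=\sum_{w\in\mathbb Z[i]}W(w)e(\operatorname{Re}(w\gamma))$. Summing over $q$ up to units,
$$W(w)=\sum_{0<|q|\le H}\frac{H^2}{|q|^2N^4}\,\hat\zeta\Big(\frac{Hw}{|q|N^2}\Big)\sum_{b\in(\mathbb Z[i]/q)^\times}e\big(-\operatorname{Re}(wb/q)\big).$$
By Möbius inversion, the inner sum has modulus at most $\sum_{t\mid q,\ t\mid w}|t|^2$. Let $\tau_H(w)$ count the divisors $t$ of $w$ with $|t|\le H$. Then
$$|W(0)|\lesssim \frac{H^4}{N^4},\qquad|W(w)|\lesssim\frac{H^2\log 2H}{N^4}\,\tau_H(w)\Big(1+\frac{|w|}{N^2}\Big)^{-d-2}.\tag{15}$$
Integrating in $\alpha$, our operator becomes
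$$\frac1{r_d(\lambda)}\sum_{|y|^2\equiv\lambda\ (2)}\ \sum_{v\in\mathbb Z}\chi(y/N)\,W\Big(\frac{\lambda-|y|^2}2-iv\Big)U(y,v).$$

The terms where the argument $w$ of $W$ vanishes give $W(0)A_\lambda$. By (14), their maximal operator has norm $\lesssim\sum_{N\ge4H}H^4N^{-2}\lesssim H^2$.

For the other terms, fix an integer $k\ge2$. We claim that, for integers $|w_1|\le2N^2$ and all $V\ge N^2$,
$$\frac1V\sum_{|v|\le V,\ (w_1,v)\ne0}\tau_H(w_1-iv)^k\lesssim_{k,\epsilon}H^\epsilon.\tag{16}$$
If $V<H^{2k}$, this follows from the divisor bound.

Otherwise, expand the power and group the $k$-tuples of divisors by their least common multiple $t$. We have $|t|\le H^k$, and each $t$ comes from $O(H^{\epsilon/2})$ tuples. The condition $t\mid w_1-iv$ confines $v$ to at most one class modulo $\ell(t)\le V$. So the left side of (16) is
$$\lesssim H^{\epsilon/2}\sum_{0<|t|\le H^k}\frac1{\ell(t)}\le H^{\epsilon/2}\sum_{j\le H^k}\frac1j\sum_{0<|\varpi|\le H^k}\frac1{|\varpi|^2}\lesssim H^\epsilon.$$

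Finally,
$$N^{-d-2}1_{|y|\le2N}\Big(1+\frac{|v|}{N^2}\Big)^{-d-2}\lesssim\sum_{j\ge1}2^{-j}\frac{1_{\mathcal B_{2^jN}}(y,v)}{|\mathcal B_{2^jN}|}.$$
Apply Hölder's inequality on each box, using (15), and (16) for each fixed $y$ with $|y|\le 2N$. The terms with $w\ne0$ are then bounded pointwise by
$$CH^{2+\epsilon}\big(\mathcal M(|f|^{k'})\big)^{1/k'},$$
uniformly in $\lambda$. Choose $k$ with $k'<r$ and apply (F2). ∎

## 7. Proof of Proposition 5 in Case B

We have $\int_{\mathbb T}|\Psi_{N,H}|\lesssim H^2/N^2$. Hence
$$|A_\lambda^Hf|\lesssim H^2N^{-d}\sum_{|y|\le2N}U(y)|f|,$$
and (F3) gives the $L^r$ bound.

For the $L^2$ bound, the scale $N=2H$ follows from (2) and (11). For $N\ge4H$, (12) gives
$$|A_\lambda^Hf|\lesssim\sum_{|q_c|\le H}\int|\omega_c(\beta)|\,|T_{N,c+\beta/N^2}f|\,d\beta,\qquad\sum_{|q_c|\le H}\int|\omega_c|\lesssim H^2.\tag{17}$$
Fix $(c,\beta)$ with $\omega_c(\beta)\ne0$, and write $T_N=T_{N,c+\beta/N^2}$. By (2) and (11), $\|T_N\|\lesssim H^{-s}$ for all $N\ge4H$.

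Decompose the central frequency by $1=\sum_L\Xi_{N,L}$, where
$$\Xi_{N,L}(\theta)=\prod_{i<j}\Phi_{N,L}(\theta_{ij})-\prod_{i<j}\Phi_{N,L/2}(\theta_{ij}).$$
Wherever $\Xi_{N,L}\ne0$, some $\theta_{ij}$ has height greater than $L/2$. Since $(S_\theta)_{ij}=\theta_{ij}$, Lemma 1 and (4) give
$$\|T_N\Xi_{N,L}(\Theta)\|\le D:=C\min(H^{-s},L^{-1/2}).$$

Take $K=C_1H^dL^m$, with $C_1$ a large integer. For $N\ge K^{10}$, these operators have the form required in Lemma 4. Here $\psi(y)=e(c|y|^2)$, $\phi(y)=\chi(y)e(\beta|y|^2)$, and $\mathcal R$ consists of the points whose coordinates have denominator at most $L$.

Apply that lemma, and use the triangle inequality for the $O(\log K)$ smaller scales. This gives
$$\sum_L\Big\|\sup_{N\ge4H}|T_N\Xi_{N,L}(\Theta)f|\Big\|\lesssim\sum_L\log^2(2HL)\min(H^{-s},L^{-1/2})\|f\|\lesssim H^{-s+\epsilon}\|f\|.$$
Together with (17), this proves the $L^2$ bound.

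In the ergodic case, each $T_N\Xi_{N,L}(\Theta)f$ tends to $0$ a.e. by Lemma 4. The last estimate justifies dominated convergence in $L$ and $\beta$. So $A_\lambda^Hf\to0$ a.e.

This completes the proof of Proposition 5, and with it the proofs of Theorems A, B and C. ∎
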